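\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[1]
\title[Bulk universality for polynomials in random matrices]{Bulk universality for polynomials in Haar and Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\newcommand\E{\mathbb{E}}
\newcommand\A{\mathcal{A}}
\newcommand\Q{\mathcal{Q}}
\newcommand\Rel{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}
\begin{abstract}
We prove that a self-adjoint polynomial in independent Haar unitary and GUE
matrices has GUE local statistics at every bulk energy outside a finite set, and
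similarly in the orthogonal case. The only hypothesis, which cannot be dropped,
is that the polynomial commutes with nothing but polynomials in itself.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
A main use of Weingarten matrices is to find the spectrum of a noncommutative
polynomial $P$ in independent Haar matrices of large size $N$. The limiting
distribution of the eigenvalues is given by free probability \cite{Voi,CS}, and
so is the norm \cite{HT,CMale}. Individual eigenvalues are harder to reach,
because their spacing is only seen by moments of degree of order $N$.
The difficulty is visible in Zinn-Justin's note \cite{ZJ}. There the Gram matrix
to be inverted is written as a product of factors $N+m_k$ for the unitary group,
or $N+m_{2k-1}$ for the orthogonal group, the $m_k$ being the Jucys--Murphy
elements. In degree of order $N$ these factors are no longer close to $N$, and
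they may be singular.

On the scale of the spacing one expects the statistics of the Gaussian
ensembles. To our knowledge this has been proved only for polynomials of a
special form, even when all the matrices are Gaussian. Apart from exactly
solvable models and deformations of the Wigner and Wishart ensembles, the closest
results are those of Figalli and Guionnet \cite{FG}, for polynomials which are
small perturbations of a single Gaussian variable, and of Che and Landon
\cite{CL}, for sums $A+UBU^*$. For polynomials in Wigner matrices, Anderson
\cite{And} (for the anticommutator) and Erd\H{o}s, Kr\"uger and Nemish \cite{EKN}
(under stability conditions) proved local laws, which describe the spectrum just
above the scale of the spacing.

We prove here the expected statement for polynomials of any degree, for both the
unitary and the orthogonal group. Gaussian matrices are included at no extra
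cost. In place of the Weingarten matrix itself we use the recursion on the degree
which underlies it (cf.\ \cite{CM}), in the form of loop equations, and we apply
it to resolvents.

\subsection{Primitive polynomials}
Let $\A$ be the complex algebra generated by {\em Haar letters}
$u_1^{\pm1},\ldots,u_q^{\pm1}$ and {\em Gaussian letters} $x_1,\ldots,x_r$, with
no relations other than $u_iu_i^{-1}=u_i^{-1}u_i=1$. Either $q$ or $r$ may be
zero. The involution is $u_i^*=u_i^{-1}$, $x_j^*=x_j$. We write $\A_n$ for the
span of the words of length at most $n$.

We substitute independent $N\times N$ matrices for the $u_i$ and $x_j$: Haar
unitary and GUE matrices if $\beta=2$, Haar orthogonal and GOE matrices if
$\beta=1$. Off-diagonal Gaussian entries have variance $1/N$. An element of $\A$
and the resulting random matrix are denoted by the same symbol.

Fix a nonconstant $P=P^*\in\A_L$, with real coefficients if $\beta=1$. We call
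$P$ {\em primitive} if its centralizer in $\A$ is $\C[P]$.

\begin{thm}
Let $P$ be primitive, with eigenvalues $\lambda_1,\ldots,\lambda_N$. There is a
finite set $\Sigma\subset\R$, outside which the limiting eigenvalue distribution
has an analytic density $\rho$, with the following property. If $E\notin\Sigma$
and $\rho(E)>0$, then for all $k\ge1$ and $O\in C_c(\R^k)$,
\[
\lim_{N\to\infty}\E\sum_{\substack{i_1,\ldots,i_k\\ \mathrm{distinct}}}
O\big(N\rho(E)(\lambda_{i_1}-E),\ldots,N\rho(E)(\lambda_{i_k}-E)\big)
=\int_{\R^k} O\,\sigma_{\beta,k}.
\]
Here $\sigma_{\beta,k}$ is the bulk correlation function, at unit density, of the
GOE $(\beta=1)$ or the GUE $(\beta=2)$. In particular
$\sigma_{2,k}(y)=\det\big(\frac{\sin\pi(y_i-y_j)}{\pi(y_i-y_j)}\big)_{i,j\le k}$.
\end{thm}

The limiting distribution has no atoms \cite{SS}, so the energies covered by the
theorem carry all of its mass. We say nothing about the points of $\Sigma$, which
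include the spectral edges.

Some hypothesis is needed. For $P=x_1^2$ or $P=u_1+u_1^{-1}$, the eigenvalues
near $E$ come from two different places in the spectrum of $x_1$ or $u_1$, and
the two families do not repel each other.

If $q=0$, Bergman's theorem \cite{Berg} says that the centralizer of $P$ is a
polynomial ring $\C[Q]$. Thus $P$ is primitive unless $P=f(Q)$ with
$\deg f\ge2$. Since $Q$ is primitive and can be chosen self-adjoint, the spectrum
of {\em every} nonconstant self-adjoint polynomial in GUE matrices is the image
under a real polynomial of a spectrum to which the theorem applies. For $r=0$
there is the following test.

\begin{lemma}
Let $r=0$, and let $\Delta\subset\R^q$ be the convex hull of the images in $\Z^q$
of the words occurring in $P$. If $\dim\Delta\ge2$ and some vertex of $\Delta$
has coprime coordinates, then $P$ is primitive.
\end{lemma}
\begin{proof}
Let $Q\ne0$ commute with $P$. For a linear form $\xi$ on $\R^q$, let $h_Q(\xi)$
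be its maximum over the words of $Q$. Order the free group by the value of $\xi$,
breaking ties with a fixed bi-invariant order. The leading words of $P$ and $Q$
commute, so they are powers of one element, and $h_Q(\xi)/h_P(\xi)$ is rational
whenever $h_P(\xi)>0$. As $\Delta=-\Delta$ and $\dim\Delta\ge2$, these $\xi$ form
a connected symmetric set. Hence the ratio is a constant $n$, and $n\ge0$ because
$h_Q(\xi)+h_Q(-\xi)\ge0$. Now let $\xi$ single out the given vertex. The leading
word $w$ of $P$ is then not a proper power, so $n$ is an integer and the leading
word of $Q$ is $w^n$. Subtract a multiple of $P^n$ from $Q$ and use induction on
$n$.
\end{proof}

{\em Example:} $x_1x_2+x_2x_1$ and $x_1x_2x_1+x_2^2$ are primitive, and so is
$a+a^*$ for $a=u_1+u_2+u_1u_2u_1^{-1}u_2^{-1}$.

The idea of the proof is to let one of the matrices diffuse while preserving its
law. The eigenvalues of $P$ then move with coefficients built from the numbers
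$\langle\psi_i,a\psi_j\rangle$, where $a\in\A$ and the $\psi_i$ are eigenvectors.
If these numbers are close to $\omega(a)\delta_{ij}$ for a single state $\omega$,
the motion is locally Dyson's Brownian motion. The local statistics are therefore
unchanged by adding a small Gaussian matrix, after which they are known
\cite{LSY}. A diffusion preserving the Haar measure was used in \cite{CL}, and
equidistribution of eigenvectors was used to remove a Gaussian component from
band matrices in \cite{XYYY}. Our main task is to derive the uniqueness of
$\omega$ from primitivity. This is done in section \ref{seclimit}. The estimates
at finite $N$ are in section \ref{secfinite}, and the comparison is in section
\ref{seccomp}.

\subsection{Loop equations}
For a letter $s$, let $\partial_s:\A\to\A\otimes\A$ be the derivation with
$\partial_ss=1\otimes1$ which kills the letters other than $s^{\pm1}$. For a Haar
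letter this forces $\partial_ss^{-1}=-s^{-1}\otimes s^{-1}$. We write
\[
\partial_sa=\sum a'\otimes a'',\qquad \partial_sP=\sum A\otimes B,
\]
with $A,B\in\A_L$. Note that $\partial_{s^*}(a^*)=\sum a''^*\otimes a'^*$.

Given a complex $N\times N$ matrix $K$, let $\nabla^s_K$ be the complex vector
field which moves only the matrix $s$, according to
\[
\nabla^s_K\,s=\begin{cases}K&\beta=2,\\ K+K^T&\beta=1,\ s\text{ Gaussian},\\
K-sK^Ts&\beta=1,\ s\text{ Haar}.\end{cases}
\]
Then $\nabla^s_Ka=\sum a'Ka''$, plus a similar sum involving $K^T$ if $\beta=1$.
Put $N_s=N-1$ if $s$ is a Haar orthogonal matrix, and $N_s=N$ otherwise. The
matrix units are denoted by $K_{\mu\nu}$, and $\tr=\frac1N\Tr$.

\begin{lemma}\label{ibp}
For a smooth function $g$ of the matrices, growing at most polynomially together
with its derivatives, $\E\,\nabla^s_Kg=N_s\,\E[\Tr(s^*K)\,g]$.
\end{lemma}
\begin{proof}
For a Gaussian letter this is ordinary integration by parts. For a Haar letter,
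$\nabla^s_K=\sum_{\mu,\nu}(Ks^*)_{\mu\nu}X_{\mu\nu}$, where $X_{\mu\nu}$ is the
invariant vector field sending $s$ to $K_{\mu\nu}s$ if $\beta=2$, and to
$(K_{\mu\nu}-K_{\nu\mu})s$ if $\beta=1$. Derivatives along $X_{\mu\nu}$ have mean
zero, and $\sum_{\mu,\nu}X_{\mu\nu}(Ks^*)_{\mu\nu}=-N_s\Tr(Ks^*)$.
\end{proof}

Let $Y$ be a product of elements of $\A$ and resolvents, so that
$\nabla^s_KY=\sum y'Ky''+\sum\tilde y'K^T\tilde y''$, the second sum being absent
if $\beta=2$. Define
\[
D(Y)=\tr(s^*Y)-\sum\tr y'\,\tr y''.
\]
Apply Lemma \ref{ibp} to $K=K_{\mu\nu}$ and $g=Y_{\mu\nu}h$, where $h$ is a
scalar function, and sum over $\mu,\nu$. With
$\nabla^s_Y=\sum Y_{\mu\nu}\nabla^s_{K_{\mu\nu}}$, we obtain the loop equation
\begin{equation}\label{loop}
\E[h\,D(Y)]=\frac{\E\,\nabla^s_Yh}{N^2}
+\frac1N\E\Big[h\Big((N-N_s)\tr(s^*Y)+\sum\tr(\tilde y'\tilde y''^T)\Big)\Big].
\end{equation}

\section{Loop equations in the limit}\label{seclimit}
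\subsection{One resolvent}
A word is {\em reduced} if no Haar letter stands next to its inverse. For a
reduced word $w$, let $e_w\in\A$ be obtained by replacing each maximal block
$x_j^n$ with $\mathsf U_n(x_j)$, where $\mathsf U_0=1$, $\mathsf U_1=x$,
$\mathsf U_{n+1}=x\mathsf U_n-\mathsf U_{n-1}$ are the Chebyshev polynomials. The
$e_w$ with $|w|\le n$ form a basis of $\A_n$. The linear form
$\tau(e_w)=\delta_{w,\emptyset}$ is the trace of a free family of Haar unitaries
and semicircular elements. The $e_w$ are an orthonormal basis of $L^2(\tau)$, on
which $\A$ acts by bounded operators.

From $\partial\mathsf U_n=\sum_{k+l=n-1}\mathsf U_k\otimes\mathsf U_l$ we get
\[
\partial_se_w=\sum_{w=w'sw''}e_{w'}\otimes e_{w''}
-\sum_{w=w's^{-1}w''}e_{w's^{-1}}\otimes e_{s^{-1}w''},
\]
where the second sum is present only for a Haar letter. So
$d_s=(\tau\otimes1)\partial_s$ erases the first letter of $w$ if it is $s$, and
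kills $e_w$ otherwise. The map $\bar d_s=(1\otimes\tau)\partial_s$ does the same
with the last letter. Letting $s$ act by left multiplication, $s-d_{s^*}$ sends
$e_w$ to $e_{sw}$ if $sw$ is reduced, and to zero otherwise. In particular
\begin{equation}\label{freeloop}
\tau(s^*a)=(\tau\otimes\tau)(\partial_sa).
\end{equation}
Define
\[
b\star_sa=b\,s^*a-b\,(d_sa)-(\bar d_sb)\,a .
\]
Equation \eqref{freeloop} applied to $ab$ says that $\tau(b\star_sa)=0$. Moreover
$e_v\star_se_w=e_{vs^*w}$ whenever $vs^*w$ is reduced. For a Gaussian letter this
is the identity
$\mathsf U_{k+1}\mathsf U_l-\mathsf U_k\mathsf U_{l-1}=\mathsf U_{k+l+1}$.

For $z\notin\R$ put $p=z-P$ and $m(a)=m_z(a)=\tau(ap^{-1})$. Apply
\eqref{freeloop} to $ap^{-1}b$, by expanding at large $z$ and continuing
analytically. The result is
\begin{equation}\label{one}
m(b\star_sa)=\sum m(bB)\,m(Aa),\qquad m(ap)=m(pa)=\tau(a).
\end{equation}
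If we cut a nonempty reduced word $w$ at a middle letter, the first equation
expresses $m(e_w)$ as a quadratic form in the values of $m$ on
$\A_{\lfloor|w|/2\rfloor+L}$. We call {\em closed system} the collection of these
equations for $1\le|w|\le2L$, together with $m(z-P)=1$. It is a square polynomial
system in the unknowns $m(e_w)$, $|w|\le2L$. The equations with $|w|>2L$ then
give all other values of $m$ recursively.

As $z\to\infty$ we have $m=O(1/z)$, so the Jacobian determinant of the closed
system is $z(1+o(1))$. A nondegenerate solution of a square polynomial system is
algebraic over its field of coefficients. Hence the $m_z(e_w)$ are algebraic
functions of $z$ (cf.\ \cite{SS}), and the Jacobian determinant is a nonzero
algebraic function. We conclude:

\begin{prop}\label{regular}
There is a finite set $\Sigma_0\subset\R$ such that, near any real
$E\notin\Sigma_0$, the function $m_z$ extends holomorphically from the upper
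half-plane, and the Jacobian of the closed system is invertible.
\end{prop}

For such an $E$, put $m_\pm=m_{E\pm i0}$, so that
$m_-(a)=\overline{m_+(a^*)}$ and $\rho(E)=-\frac1\pi\im m_+(1)$. If $\rho(E)>0$,
define
\[
\omega(a)=\frac{m_-(a)-m_+(a)}{2\pi i\,\rho(E)}
=\lim_{\eta\downarrow0}\frac{\eta}{\pi\rho(E)}\,
\tau\big(a\,|E+i\eta-P|^{-2}\big).
\]
This is a state on $\A$: $\omega(1)=1$ and $\omega(a^*a)\ge0$.

\subsection{Stable ideals}
Define linear maps $\Lambda_s:\A\to\A$, depending on $z$, by
\[
\Lambda_sa=d_sa+\sum m(Aa)\,B .
\]
They send $\A_n$ into $\A_{\max(n-1,L)}$. At a real point $E\notin\Sigma_0$ we
take $m=m_+$ and $p=E-P$.

\begin{lemma}\label{relations}
We have $\Lambda_s(ap)=(d_sa)p$ and
\begin{equation}\label{cuntz}
\sum_s(s-\Lambda_{s^*})\Lambda_sa=a-m(a)\,p .
\end{equation}
If $s$ is a Haar letter, then also $\Lambda_{s^*}\Lambda_s=0$ and
$\Lambda_s\,s\,\Lambda_s=\Lambda_s$.
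\end{lemma}
\begin{proof}
By continuity we may assume $z\notin\R$. The identity $\tau(b\star_sy)=0$ reads
$\tau(b\,d_sy)=\tau((bs^*-\bar d_sb)y)$, and it extends to $y\in L^2(\tau)$
because $d_s$ is a contraction. For $y=ap^{-1}$ its right-hand side equals
$m(b\,\Lambda_sa)$, by \eqref{one}. As $b$ is arbitrary,
\[
d_s(ap^{-1})=(\Lambda_sa)p^{-1}.
\]
So the injective map $a\mapsto ap^{-1}$, which commutes with left multiplication,
turns $\Lambda_s$ into $d_s$. The corresponding relations for the $d_s$, such as
$\sum_s(s-d_{s^*})d_sy=y-\tau(y)$, are clear on the basis $e_w$.
\end{proof}

Call a left ideal of $\A$ {\em stable} if it contains $p$ and is preserved by all
the $\Lambda_s$. Both $\A p$ and $\A$ are stable.

We need some classical ring theory \cite{Cohn,Lewin,Wong}. For every field
$\K\supset\C$, the ring $\A_\K=\K\otimes\A$ is a free ideal ring. In particular
it has no zero divisors, and each left ideal is a free module with a well-defined
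rank. Furthermore, the principal left ideals containing a given nonzero element
are closed under finite sums and intersections, and they form a lattice of finite
length.

\begin{prop}\label{simple}
If $P$ is primitive, there is a finite set $\Sigma\supset\Sigma_0$ such that for
real $E\notin\Sigma$ the only stable ideals are $\A p$ and $\A$.
\end{prop}
Step (ii) below is in the spirit of the finite-dimensional description of modules
over free group algebras, see \cite{AD}. Steps (iii) and (iv) are a version for
$\A$ of Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vol}.
\begin{proof}
(i) {\em Passage to a generic energy.} Suppose that there are distinct energies
$E_1,E_2,\ldots$ with stable ideals $\A(E_n-P)\subsetneq I_n\subsetneq\A$. By
Lemma \ref{relations}, if $a\notin\A p$ then $\Lambda_sa\notin\A p$ for some $s$.
Iterating, we find that $I_n\cap\A_L\not\subset\A(E_n-P)$.

Let $\K$ be the ultrapower of $\C$ along a nonprincipal ultrafilter on the
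integers. It is algebraically closed, and the class $\zeta$ of $(E_n)$ is
transcendental over $\C$. The elements of $\A_\K$ are the classes of sequences of
bounded degree in $\A$. So $m$ and the $\Lambda_s$ are defined on $\A_\K$, and
they satisfy Lemma \ref{relations} with $p=\zeta-P$. The sequences $a_n\in I_n$
of bounded degree define a stable ideal $I$ with
$\A_\K p\subsetneq I\subsetneq\A_\K$.

(ii) {\em $I$ is principal.} Let $\varepsilon$ be the character of $\A_\K$ with
$\varepsilon(u_i)=1$, $\varepsilon(x_j)=0$. Since $I$ is free, its rank is the
dimension of $I/(\ker\varepsilon)I$. Consider
\[
Ta=\sum_s(s-\varepsilon(s))\Lambda_sa
=a-m(a)p+\sum_s(\Lambda_{s^*}-\varepsilon(s))\Lambda_sa .
\]
The first expression shows that $TI\subset(\ker\varepsilon)I$. The second shows
that $T$ preserves the space of elements of $I$ of degree at most $n$, for every
$n\ge L$.

Suppose that $Ta=0$, that is
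\[
\sum_jx_j\Lambda_{x_j}a+\sum_i(u_i-1)
\big(\Lambda_{u_i}a-u_i^{-1}\Lambda_{u_i^{-1}}a\big)=0 .
\]
Applying $(\varepsilon\otimes1)\partial_s$ with $s=x_j$ or $s=u_i$ gives
$\Lambda_{x_j}a=0$ and $\Lambda_{u_i}a=u_i^{-1}\Lambda_{u_i^{-1}}a$. Applying
$\Lambda_{u_i^{-1}}$ to the last equation gives $\Lambda_{u_i^{-1}}a=0$, by Lemma
\ref{relations}. Hence all $\Lambda_sa$ vanish, and $a\in\K p$ by \eqref{cuntz}.
On each of the finite-dimensional spaces above, $T$ therefore has a cokernel of
dimension at most one. It follows that $\dim I/TI\le1$, so $I$ has rank one.

(iii) {\em $p$ is irreducible over $\Bbbk=\C(\zeta)$.} A factorization of $p$ in
$\A_\Bbbk$ can be rewritten as $c(\zeta)p=fg$, where $c$ is a scalar polynomial
and $f,g\in\A[\zeta]$ vanish at no complex value of $\zeta$. Since $\A$ has no
zero divisors, $c$ has no root and is constant. Then one of $f,g$ has degree zero
in $\zeta$. It divides the leading coefficient $1$ of $p$, so it is a unit.

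(iv) {\em Conclusion.} By (ii) we can choose a maximal proper principal left
ideal $J\supset I$. The group $\mathrm{Aut}(\K/\Bbbk)$ has fixed field $\Bbbk$.
The intersection of the conjugates of $J$ under this group is a finite
intersection, hence principal. Being invariant, it is defined over $\Bbbk$, where
it also has rank one. By (iii) it equals $\A_\K p$.

Take a minimal family of conjugates with this intersection. It has at least two
members. Let $J'$ be one of them and $J''$ the intersection of the others. Then
$J'\cap J''=\A_\K p$, and $J'+J''=\A_\K$ by maximality of $J'$. Pick $h\in J''$
with $1-h\in J'$. We have $ph=p-p(1-h)\in J'\cap J''$. Also $h$ is congruent to
$1$ and to $0$ modulo two proper ideals containing $p$. Thus
\[
ph\in\A_\K p,\qquad h\notin\K+\A_\K p .
\]
Expanding in a basis of $\K$ over $\Bbbk$ and clearing denominators, we find
$h\in\A[\zeta]$ with $ph\in\A[\zeta]p$ and $h\notin\Bbbk+\A_\Bbbk p$. Divide:
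$h=h_1p+h_0$ with $h_0\in\A$. The commutator $ph_0-h_0p=h_0P-Ph_0$ lies in
$\A[\zeta]p$ and does not involve $\zeta$, so it is zero. By primitivity
$h_0=f(P)$ for a polynomial $f$. But then $h\equiv f(\zeta)$ modulo
$\A[\zeta]p$, a contradiction.
\end{proof}

\subsection{Two resolvents}
From now on $P$ is primitive, $E\notin\Sigma$ is fixed with $\rho(E)>0$, and
$p=E-P$. Let $\Rel_\pm\subset\A$ be the span of $\A p$, of $p\A$, and of the
elements
\begin{equation}\label{two}
b\star_sa-\sum m_+(Aa)\,bB-\sum m_\pm(bB)\,Aa
\end{equation}
for all $a,b\in\A$ and all letters $s$. These are the expressions which the loop
equations with two resolvents will control.

\begin{prop}\label{unique}
We have $\Rel_+=\A$ and $\Rel_-=\ker\omega$. Moreover $\omega(a^*a)=0$ only if
$a\in\A p$.
\end{prop}
\begin{proof}
A linear form vanishing on $\Rel_+$ solves the linearized closed system. It
vanishes on $\A_{2L}$ by Proposition \ref{regular}, and then on every $e_w$ by
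induction on $|w|$.

Subtracting the equations \eqref{one} for $m_+$ and $m_-$ shows that $\omega$
vanishes on $\Rel_-$. We must prove that any linear form $\phi$ vanishing on
$\Rel_-$ is a multiple of $\omega$. Replace $b,s$ with $b^*,s^*$ in \eqref{two}.
Since $\partial_{s^*}P=\sum B^*\otimes A^*$, the element with the lower sign
becomes
\[
b^*sa-b^*\Lambda_{s^*}a-(\Lambda_sb)^*a .
\]
Hence $\Rel_-^*=\Rel_-$, and we may assume $\phi(a^*)=\overline{\phi(a)}$. Next
replace $a$ with $\Lambda_sa$, sum over $s$ and use \eqref{cuntz}. This gives
\begin{equation}\label{invariance}
\phi(b^*a)=\sum_s\phi\big((\Lambda_sb)^*\Lambda_sa\big).
\end{equation}
If $\phi$ is positive, the left ideal $\{a:\phi(a^*a)=0\}$ is therefore stable.
By Proposition \ref{simple}, either it equals $\A p$ or $\phi=0$. This proves the
last assertion.

In general we argue as in the Perron--Frobenius theorem. On the
finite-dimensional space $\A_L/(\A_L\cap\A p)$ the form $\omega(b^*a)$ is
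positive definite. Choose $c\in\R$ such that $(c\omega-\phi)(b^*a)$ is positive
semidefinite and degenerate on this space. Long enough products of the
$\Lambda_s$ send any given element into $\A_L$, so by \eqref{invariance}
$c\omega-\phi$ is positive on all of $\A$. It has a null vector outside $\A p$,
hence it is zero.
\end{proof}

The following quantity will be the diffusion constant of the eigenvalues. For
$\theta=\sum_\alpha A_\alpha\otimes B_\alpha$, put
\[
c(\theta)=\sum_{\alpha,\alpha'}\omega(A_\alpha A_{\alpha'}^*)\,
\omega(B_{\alpha'}^*B_\alpha).
\]

\begin{lemma}\label{positive}
There is a letter $s$ such that $c(\partial_sP)>0$.
\end{lemma}
\begin{proof}
By Proposition \ref{unique}, $c$ is the square of a norm on
$(\A/p\A)\otimes(\A/\A p)$. If the lemma fails, each $\partial_sP$ can thus be
written as a sum of terms $A\otimes B$ with $A\in p\A$ or $B\in\A p$. We have
\[
\omega(b\star_sa)=\sum\big(m_+(Aa)\,\omega(bB)+m_-(bB)\,\omega(Aa)\big).
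\]
If $A=pA_0$, then $\omega(Aa)=0$ and $m_+(Aa)=\tau(A_0a)$, which vanishes when
$a=e_w$ with $w$ long. The case $B\in\A p$ is symmetric. So $\omega(e_w)=0$ for
all long $w$, which means that $\omega(a)=\tau(ah)$ for some $h\in\A$. Now
$\omega(\A p)=0$ forces $ph=0$, hence $h=0$. This contradicts $\omega(1)=1$.
\end{proof}

\section{Loop equations at finite \texorpdfstring{$N$}{N}}\label{secfinite}
We allow a small perturbation of $P$. Let $V$ be a deterministic Hermitian
matrix, real if $\beta=1$, with $\|V\|\le N^{-2/5}$, and put
\[
H=P+V,\qquad R=R(z)=(z-H)^{-1},\qquad \eta=\im z .
\]
All estimates are uniform in $V$. We write $\|Y\|_2^2=\tr Y^*Y$.

As usual, $\xi\prec\xi'$ or $\xi=O_\prec(\xi')$ means that for every $\epsilon>0$
the event $|\xi|>N^\epsilon\xi'$ is {\em negligible}: its probability decays
faster than any power of $N$. Each $a\in\A$ has bounded norm outside a negligible
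event. All quantities below are bounded by a power of $N$ times a polynomial in
the $\|x_j\|$, so negligible events can be ignored in expectations. By a net
argument, bounds on resolvents hold simultaneously for all $z$ in the stated
ranges.

\subsection{Local law}
The first lemma uses the standard recursive moment method, see e.g.\ \cite{HKR}.

\begin{lemma}\label{defect}
Fix $a,b\in\A$. Then $\tr a-\tau(a)\prec1/N$. If $1/N\le\eta\le1$ and
$1+\tr|R|\prec\Theta$ for a deterministic $\Theta$, then
$D(aRb)\prec\Theta/(N\eta)$.
\end{lemma}
\begin{proof}
We begin with the second claim. Let $Y=aRb$, $D=D(Y)$ and
$\kappa=\Theta/(N\eta)$. We have $\|R\|\le1/\eta$ and
$\|R\|_2^2\prec\Theta/\eta$. Hence the normalized trace of a product of fixed
elements of $\A$ and of $j\ge1$ factors $R$ or $R^*$ is
$O_\prec(\Theta\eta^{1-j})$. Transposes cause no difficulty, since for $\beta=1$
we have $R^T=R$ and $s^T=s^*$.

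Each term of $D$ is a product of at most two traces, with at most one resolvent
in each. Applying $\nabla^s_Y$ to one of them produces at most three resolvents.
So $N^{-2}\nabla^s_YD$ and $N^{-2}\nabla^s_Y\bar D$ are $O_\prec(\kappa^2)$. The
coefficient of $h$ in the last term of \eqref{loop} is $O_\prec(\kappa)$. Taking
$h=D^{n-1}\bar D^n$, we get for all $n$ and $\epsilon>0$, and for large $N$,
\[
\E|D|^{2n}\le N^\epsilon\big(\kappa\,\E|D|^{2n-1}+\kappa^2\,\E|D|^{2n-2}
+\kappa^{2n}\big).
\]
The inequalities of H\"older and Markov give $D\prec\kappa$.

Without resolvents the same argument gives $D(a)\prec1/N$. Comparing with
\eqref{freeloop}, we obtain the first claim by induction on the length of words.
\end{proof}

\begin{prop}\label{local}
There is $c_0>0$ such that for all $a\in\A$ and $0<\epsilon<1/2$, in the range
$|\re z-E|\le c_0$, $N^{-1+\epsilon}\le\eta\le c_0$,
\[
\tr(aR)-m_z(a)\prec\frac1{N\eta}+N^{-2/5},\qquad \tr|R|\prec1 .
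\]
\end{prop}
\begin{proof}
Choose $c_0\le1$ so that the conclusions of Proposition \ref{regular} hold on the
closed rectangle $|\re z-E|\le c_0$, $0\le\eta\le c_0$. Let $\Delta(z)$ be the
maximum of $|\tr(e_wR)-m_z(e_w)|$ over $|w|\le2L$.

Suppose that $1+\tr|R|\prec\Theta$. By Lemma \ref{defect}, the form
$a\mapsto\tr(aR)$ satisfies the first equation of \eqref{one} up to
$O_\prec(\Theta/(N\eta))$. Also
$\tr((z-P)R)-1=\tr(VR)\prec\Theta N^{-2/5}$. The closed system is quadratic with
invertible Jacobian, so
\begin{equation}\label{boot}
\Delta\le C\Delta^2+O_\prec\Big(\frac\Theta{N\eta}+\Theta N^{-2/5}\Big).
\end{equation}
At $\eta=c_0$, $\Delta$ is smaller than any given constant outside a negligible
event. This follows from the first claim of Lemma \ref{defect}, on approximating
the resolvent by polynomials.

Assume now that $\tr|R|\prec1$ for $\eta\ge\eta_*$; this is trivial for
$\eta_*=c_0$. Since $\eta\tr|R|$ increases with $\eta$, we may take
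$\Theta=N^{\epsilon/2}$ for
$\eta\ge\max(\eta_*N^{-\epsilon/2},N^{-1+\epsilon})$. On this larger range the
last term of \eqref{boot} is at most a negative power of $N$. By continuity in
$\eta$, starting from $c_0$, so is $\Delta$. In particular $\im\tr R$ is bounded
there. The inequality
\[
\frac1{|x+i\eta|}\le C+C\sum_{j\ge0:\ 2^j\eta\le c_0}
\frac{2^j\eta}{x^2+(2^j\eta)^2}
\]
then gives $\tr|R|\prec1$ on the larger range, and \eqref{boot} holds there with
$\Theta=1$. After a bounded number of such steps the proposition is proved for
$a\in\A_{2L}$. Longer words follow by induction, from the approximate form of
\eqref{one}.
\end{proof}

As $\epsilon$ is arbitrary, monotonicity extends the bound $\tr|R|\prec1$ down to
$\eta=1/N$. In particular $\|R\|_2\prec\eta^{-1/2}$, and the number of
eigenvalues within $O(1/N)$ of $E$ is $O_\prec(1)$.

\subsection{Eigenvectors}
Let $\lambda_i$ and $\psi_i$ now denote the eigenvalues and orthonormal
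eigenvectors of $H$, the latter real if $\beta=1$. Latin indices refer to this
basis: $a_{ij}=\langle\psi_i,a\psi_j\rangle$. As in \cite{CES}, we estimate these
numbers through traces with two resolvents. Here their expectations suffice.

\begin{prop}\label{eth}
For every $a\in\A$,
\[
\E\sum_{i,j:\ |\lambda_i-E|,\,|\lambda_j-E|\le N^{-4/5}}
|a_{ij}-\omega(a)\delta_{ij}|^2\prec N^{-1/10}.
\]
\end{prop}
\begin{proof}
It is enough to treat an element $v=v^*$ with $\omega(v)=0$. Let $z=E+i\eta$,
where $\eta$ is either $\eta_0=N^{-3/5}$ or $\eta_1=N^{-4/5}$. Put $R_+=R$,
$R_-=R^*$ and
\[
\phi_\pm(b)=\tr(bRvR_\pm).
\]
By Proposition \ref{unique}, for each sign $v$ is a finite linear combination,
independent of $N$, of elements \eqref{two} and elements of $\A p+p\A$. We
estimate $\E\phi_\pm$ on each of them. Let
\[
\Psi(\eta)=\eta\max_{\pm,b}|\phi_\pm(b)|+\eta^{3/2}\max_\pm\|RvR_\pm\|_2,
\]
where $b$ runs over the finitely many elements which occur below. The bounds on
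$\|R\|$ and $\|R\|_2$ give $\Psi\prec1$.

Apply \eqref{loop} with $h=1$ and $Y=aRvR_\pm b$. Explicitly,
\begin{align*}
D(Y)={}&\phi_\pm(bs^*a)-\sum\tr(a')\,\phi_\pm(ba'')-\sum\phi_\pm(b'a)\tr(b'')\\
&-\sum\tr(AaR)\,\phi_\pm(bB)-\sum\tr(bBR_\pm)\,\phi_\pm(Aa)\\
&-\sum\tr(v'aR)\tr(bv''R_\pm).
\end{align*}
The last sum is $O_\prec(1)$. In the other sums we replace the coefficients of
$\phi_\pm$ with their limits, given by $\tau$, $m_+$ and $m_\pm$. By Lemma
\ref{defect} and Proposition \ref{local}, each coefficient changes by
$O_\prec(1/(N\eta))$. What remains is the value of $\phi_\pm$ on the element
\eqref{two}.

Next consider the transposed terms in \eqref{loop}. Those obtained by
differentiating $v$ are $O_\prec(1/(N\eta))$. The others contain the block
$RvR_\pm$ and at most one further resolvent, so they are
\[
\prec N^{-1}\eta^{-1/2}\|RvR_\pm\|_2\le\Psi/(N\eta^2).
\]
The term containing $N-N_s$ is smaller still. Altogether, $\E\phi_\pm$ is
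$O_\prec(1+\E\Psi/(N\eta^2))$ on each element \eqref{two}. Finally, writing
$p=(z-H)+V-i\eta$, or the same with $\bar z$, we see that $\phi_\pm(bp)$ and
$\phi_\pm(pb)$ are $O_\prec(N^{-2/5}/\eta)$. Therefore
\[
\E\phi_\pm(v)\prec\frac{N^{-2/5}}\eta+\frac{\E\Psi(\eta)}{N\eta^2}.
\]

Let $\Pi_\eta$ be the spectral projector of $H$ on $[E-\eta,E+\eta]$, and put
$\Xi(\eta)=\Tr(\Pi_\eta v\Pi_\eta v)$. Since $\Pi_\eta\le-2\eta\im R$,
\[
\Xi(\eta)\le4N\eta^2\tr(v\im R\,v\im R)
=2N\eta^2\re\big(\phi_-(v)-\phi_+(v)\big).
\]
Hence
\begin{equation}\label{pass}
\E\,\Xi(\eta)\prec N^{3/5}\eta+\E\Psi(\eta).
\end{equation}

We use this twice. First, $\Psi\prec1$ gives $\E\,\Xi(\eta_0)\prec1$. Now take
$\eta=\eta_1$, and write $v=v_0+(1-\Pi)v+\Pi v(1-\Pi)$, where $\Pi=\Pi_{\eta_0}$
and $v_0=\Pi v\Pi$. We have
\[
\|v_0\|_2^2=\Xi(\eta_0)/N,\qquad \|R_\pm bR\|_2\prec\eta_1^{-3/2},\qquad
\|R(1-\Pi)\|_2\prec\eta_0^{-1/2},
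\]
the last bound by comparison with $R(E+i\eta_0)$. The Cauchy--Schwarz inequality
then yields
\[
\Psi(\eta_1)\prec\Big(\frac{\Xi(\eta_0)}{N\eta_1}\Big)^{1/2}
+\Big(\frac{\eta_1}{\eta_0}\Big)^{1/2}.
\]
Thus $\E\Psi(\eta_1)\prec N^{-1/10}$, and \eqref{pass} at $\eta_1$ is the desired
estimate.
\end{proof}

\section{Comparison with the Gaussian ensembles}\label{seccomp}
Fix real functions $f_1,\ldots,f_k\in C_c^\infty(\R)$, and consider the
observable
\[
F(H)=\prod_{l=1}^k\Tr f_l\big(N(H-E)\big).
\]
Let $W$ be a further independent GOE or GUE matrix, according to the value of
$\beta$.

\begin{prop}\label{compare}
There is a real constant $\gamma$, depending only on $P$, $E$ and $\beta$, such
that for $t=N^{-1+1/30}$,
\[
\E F(P+\sqrt t\,W+\gamma t)-\E F(P)\prec N^{-1/60}.
\]
\end{prop}
\begin{proof}
We first work with $H=P+V$, as in section \ref{secfinite}. Denote by $F'$ and
$F''$ the differentials of $F$ at $H$, extended to complex matrices by linearity.
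Perturbation theory gives
\[
F'[M]=\sum_iF_iM_{ii},\qquad
F''[M,M^*]=\sum_{i,j}\big(F_{ij}M_{ii}\overline{M_{jj}}+G_{ij}|M_{ij}|^2\big).
\]
Here $F_{ij}$ comes from differentiating two different factors of $F$, and
$G_{ij}=(F_i-F_j)/(\lambda_i-\lambda_j)$, understood as a derivative when
$\lambda_i=\lambda_j$.

Call $i$ {\em close} if $N(\lambda_i-E)$ lies in the support of some $f_l$. There
are $O_\prec(1)$ close indices. The coefficients $F_i$ and $F_{ij}$ vanish unless
all their indices are close, and $G_{ij}$ vanishes unless one of its indices is
close. Their sizes are
\[
F_i\prec N,\qquad F_{ij}\prec N^2,\qquad
G_{ij}\prec\frac{N^2}{1+N|\lambda_i-\lambda_j|}.
\]
To separate the effect of distant eigenvalues, put $\eta_2=N^{-9/10}$ and
$g_j=\re(E+i\eta_2-\lambda_j)^{-1}$, and write
\[
G_{ij}=F_ig_j+g_iF_j+\tilde G_{ij}.
\]
From $\tr|R|\prec1$ we get $\sum_{i,j}(|F_{ij}|+|\tilde G_{ij}|)\prec N^2$. Call
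$j$ {\em far} if $|\lambda_j-E|>\eta_1=N^{-4/5}$. For $i$ close and $j$ far we
have $\tilde G_{ij}\prec N\eta_2/|\lambda_j-E|^2$. Hence the sum of
$|\tilde G_{ij}|$ over the pairs containing a far index is
$O_\prec(N^2\eta_2/\eta_1)=O_\prec(N^{19/10})$.

Let $\theta=\sum_\alpha A_\alpha\otimes B_\alpha$ be either $1\otimes1$ or
$\partial_sP$, with $s$ as in Lemma \ref{positive}. Let
$M_{\mu\nu}=\sum_\alpha A_\alpha K_{\mu\nu}B_\alpha$ if $\beta=2$, and let
$M_{\mu\nu}$ be the sum of this matrix and its transpose if $\beta=1$. Define
\[
\Q_\theta=\frac1N\sum_{\mu,\nu}F''[M_{\mu\nu},M_{\mu\nu}^*].
\]
For $\beta=2$, the sum
$\sum_{\mu,\nu}(M_{\mu\nu})_{ij}\overline{(M_{\mu\nu})_{kl}}$ equals
\[
C_{ij,kl}=\sum_{\alpha,\alpha'}(A_\alpha A_{\alpha'}^*)_{ik}\,
(B_{\alpha'}^*B_\alpha)_{lj}.
\]
For $\beta=1$ it equals $C_{ij,kl}+C_{ji,lk}+C_{ij,lk}+C_{ji,kl}$. All these
numbers are $O_\prec(1)$.

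Let $\delta$ be the maximum of $|a_{ij}-\omega(a)\delta_{ij}|$ over the indices
which are not far and over the finitely many $a\in\A$ occurring in this proof.
Proposition \ref{eth} gives $\E\delta\prec N^{-1/20}$. If none of the four
indices is far, then
\[
C_{ij,kl}=c(\theta)\,\delta_{ik}\delta_{jl}+O_\prec(\delta).
\]
So the contribution of $F_{ij}$ and $\tilde G_{ij}$ to $\Q_\theta$ is
$c(\theta)\Q+O_\prec(N\delta+N^{9/10})$, where $\Q$ does not depend on $\theta$.

It remains to consider $F_ig_j$; the term $g_iF_j$ is symmetric. Multiplied by
$C_{ij,ij}$ or $C_{ji,ji}$, it gives expressions of the form
\[
\frac1N\sum_{i,j}F_ig_j\,a_{ii}b_{jj}
=\tr\big(b\re R(E+i\eta_2)\big)\sum_iF_ia_{ii}.
\]
By Proposition \ref{local} this equals
$\frac12(m_++m_-)(b)\,\omega(a)\,F'[1]+O_\prec(N\delta+N^{9/10})$. The two
remaining terms for $\beta=1$ contribute $O_\prec(1/\eta_2)=O_\prec(N^{9/10})$,
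because $|g_j|\le1/\eta_2$ and $\sum_j|a_{ij}b_{ij}|\le\|a\|\,\|b\|$. In summary,
for some constant $\gamma(\theta)$,
\begin{equation}\label{generator}
\Q_\theta=c(\theta)\,\Q+\gamma(\theta)F'[1]+O_\prec(N\delta+N^{9/10}).
\end{equation}

We now use the invariance of the law of the matrices. For $\theta=\partial_sP$ we
have $M_{\mu\nu}=\nabla^s_{K_{\mu\nu}}P$. Apply Lemma \ref{ibp} to
$g=F'[M_{\mu\nu}^*]$ and $K=K_{\mu\nu}$, and sum over $\mu,\nu$. We get
\[
\E\big[\Q_{\partial_sP}+F'[Z]\big]=0,\qquad
Z=\frac1N\sum_{\mu,\nu}\big(\nabla^s_{K_{\mu\nu}}M_{\mu\nu}^*
-N_s(s^*)_{\nu\mu}M_{\mu\nu}^*\big).
\]
Since $\sum K_{\mu\nu}aK_{\nu\mu}=\Tr a$ and $\sum K_{\mu\nu}aK_{\mu\nu}=a^T$,
the matrix $Z$ is a finite sum of terms $\tr(a)\,b$ and $b/N$, with $a,b\in\A$
fixed. By Lemma \ref{defect} it is within $O_\prec(1/N)$, in norm, of a fixed
$Z_0\in\A$. Hence $F'[Z]=\omega(Z_0)F'[1]+O_\prec(N\delta+1)$.

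Use \eqref{generator} for both values of $\theta$ to eliminate $\Q$, recalling
that $c(1\otimes1)=1$ and $c(\partial_sP)>0$. Taking real parts, we find a real
constant $\gamma$ such that, uniformly in $V$,
\begin{equation}\label{stationary}
\E\Big[\frac\beta4\,\Q_{1\otimes1}+\gamma F'[1]\Big]\prec N^{19/20}.
\end{equation}

Finally, take $V=\sqrt{t'}\,W+\gamma t'$ with $0\le t'\le t$. Then
$\|V\|\le N^{-2/5}$ outside a negligible event. By Gaussian integration by parts,
the left-hand side of \eqref{stationary}, averaged over $W$, is
$\frac{d}{dt'}\E F(P+V)$. Integrating over $t'$ gives the bound
$tN^{19/20}=N^{-1/60}$.
\end{proof}

The last ingredient is the fixed energy universality of Dyson's Brownian motion,
due to Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}. It is written out there for
$\beta=1$ and holds in both symmetry classes. We need the following special case.

\begin{prop}[Landon, Sosoe and Yau]\label{dbm}
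Let $t=N^{-1+1/30}$ and $E_0\in\R$. Let $H_0$ be a deterministic Hermitian
matrix, real if $\beta=1$, such that $\|H_0-E_0\|\le N^C$ and
\[
C^{-1}\le-\im\tr(z-H_0)^{-1}\le C
\]
for $|\re z-E_0|\le N^{-1/10}$ and $N^{-1+1/60}\le\im z\le10$. Let $\rho_t$ be
the density of the free convolution of the eigenvalue distribution of $H_0$ with
the semicircle law of variance $t$. Then the correlation functions of
$H_0+\sqrt t\,W$, centered at $E_0$ and rescaled by $N\rho_t(E_0)$, converge to
the $\sigma_{\beta,k}$ against test functions in $C_c^\infty(\R^k)$, uniformly in
$H_0$ and $E_0$.
\end{prop}

\begin{proof}[Proof of the theorem]
Condition on $H_0=P$, and take $E_0=E-\gamma t$. Proposition \ref{local} with
$V=0$ shows that the hypotheses of Proposition \ref{dbm} hold outside a
negligible event. For $c_0\le\im z\le10$ one uses the monotonicity of
$\eta\im\tr R$.

Let us check that $\rho_t(E_0)=\rho(E)+o(1)$ outside a negligible event. For
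$\im z>0$, the Stieltjes transform of the free convolution is the unique solution
$\xi$ in the lower half-plane of $\xi=\tr R(z-t\xi)$. Let $|z-E_0|\le t$, and let
$\xi$ range over a fixed closed disc centered at $m_+(1)$ and contained in the
open lower half-plane. Then $z-t\xi=E+O(t)$, and its imaginary part is at least a
constant times $t$. By Proposition \ref{local},
$\tr R(z-t\xi)=m_+(1)+o(1)$ uniformly. The map $\xi\mapsto\tr R(z-t\xi)$
therefore has a fixed point in the disc, equal to $m_+(1)+o(1)$. Letting
$z\to E_0$ proves the claim.

Replacing $\rho_t(E_0)$ with $\rho(E)$ changes a test function by $o(1)$,
uniformly and on a fixed compact set. So the correlation functions of
$P+\sqrt t\,W+\gamma t$, centered at $E$ and rescaled by $N\rho(E)$, converge to
the $\sigma_{\beta,k}$.

When $O$ is a product of smooth functions of one variable, the sum over distinct
indices in the theorem is a linear combination of observables $F$. By Proposition
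\ref{compare}, its expectation has the same limit for $P$ as for
$P+\sqrt t\,W+\gamma t$. Linear combinations of such products approximate any
$O\in C_c(\R^k)$ uniformly, with supports in a fixed compact set. This completes
the proof.
\end{proof}

\end{document}
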